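\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mdframed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\opt}{opt}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\on}{\{\pm1\}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}

\title{Semi-random Boolean CSPs can be strongly refuted\\ in almost linear time}
\author{Claude}
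\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We strongly refute semi-random instances of every Boolean constraint satisfaction problem in almost linear time, with no logarithmic loss in the number of constraints. For $k$-XOR on $n$ variables with arbitrary left-hand sides and $m\ge Cn^{k/2}$ random right-hand sides, our algorithm runs in time $O(m)$ for every $k\ne3$, and in time $m^{1+\delta}$ for $k=3$. It is sound on every input, except with probability $\exp(-n^{\Omega(1)})$ over its own coins. A second algorithm is always sound, and runs in time $m^{1+\delta}$ for even $k$ and $m^{1+1/k+\delta}$ for odd $k$. Here $\delta>0$ is arbitrary, and $C$ depends on $k$, $\delta$ and the strength of the refutation. For odd $k$, earlier algorithms at this density work with a matrix that has $\Omega(n^{k-1})$ rows, even when the instance is fully random.

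\smallskip
The first algorithm never builds a matrix. It looks for collisions between random walks in a Kikuchi graph on $n^{\lceil k/2\rceil}$ vertices, and sees about the square root of that many. Small dense pieces of the graph, which would otherwise cost a logarithmic factor, are removed by a locally computable greedy packing and refuted by brute force.
\end{abstract}

\tableofcontents

\section{Introduction}

To refute a constraint satisfaction problem (CSP) is to establish that it has no good solution. On random inputs this task is a standard test case in average-case complexity. Its presumed hardness on sparse instances is used in hardness of approximation, learning theory and cryptography~\cite{Fei02,AOW15}.

Let $P:\on^k\to\{0,1\}$ be a predicate. An instance of $\CSP(P)$ lists $m$ constraints on $n$ Boolean variables, each applying $P$ to $k$ literals. Its \emph{value} is the largest fraction of constraints that one assignment satisfies. In Feige's \emph{semi-random} model~\cite{Fei07}, an adversary picks the variables of every constraint, and each occurrence is then negated independently with probability $1/2$.

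An algorithm that \emph{$\alpha$-refutes} such instances answers ``refuted'' or ``unknown''. It must answer ``refuted'' with high probability, whatever the adversary picked. Its \emph{soundness error} is the largest probability, over its own coins only, with which it answers ``refuted'' on any instance of value above $\alpha$. If the soundness error is zero, a successful run is a certificate in the usual sense. The refutation is \emph{strong} when $\alpha$ is bounded away from $1$.

For $k$-XOR the benchmark is $n^{k/2}$ constraints. It was reached for fully random instances, up to logarithmic factors, in~\cite{AOW15,BM16}. Sum-of-squares lower bounds indicate that polynomial time cannot do substantially better~\cite{KMOW17}. Abascal, Guruswami and Kothari~\cite{AGK21} reached it in the semi-random model. They $(1/2+\eps)$-refute with $O(n^{k/2}\log^3 n/\eps^5)$ constraints in polynomial time, and they ask whether the logarithms can be removed.

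Later work has concentrated on the number of constraints. Our subject is the running time. For odd $k$, every refutation algorithm that we know at this density bounds the norm of a matrix with $\Omega(n^{k-1})$ rows. For large $k$, this is almost the square of the size of the input.

\subsection{Our results}

We show that almost linear time suffices, and that it suffices without logarithmic factors in the number of constraints. Let $\opt_\ell(P)$ be the maximum of $\E P$ over all $\ell$-wise uniform distributions on $\on^k$.

\begin{theorem}\label{thm:csp}
Fix $P:\on^k\to\{0,1\}$, an integer $2\le\ell\le k$ and $\delta>0$. There is a constant $C$ such that, for all $0<\eps<1/2$, semi-random instances of $\CSP(P)$ with $m\ge\eps^{-C}n^{\ell/2}$ constraints can be $(\opt_\ell(P)+\eps)$-refuted
\begin{enumerate}
\item[(a)] with soundness error $\exp(-n^{\Omega(1)})$, in time $O(m)$ if $\ell\ne3$ and $O(mn^\delta)$ if $\ell=3$;
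\item[(b)] with soundness error zero, in time $\eps^{-C}mn^{\delta}$ if $\ell$ is even and $\eps^{-C}mn^{1/2+\delta}$ if $\ell$ is odd.
\end{enumerate}
\end{theorem}

This covers both regimes of~\cite[Theorem 1.1]{AGK21}. If $P^{-1}(1)$ supports no $\ell$-wise uniform distribution, then $\opt_\ell(P)<1$. If $\ell\ge\deg P$, then $\opt_\ell(P)$ is the expected value of a random assignment.

\medskip\noindent\textbf{The XOR case.}
By the usual Fourier expansion, Theorem~\ref{thm:csp} follows from its special case for XOR.

\begin{theorem}[Main]\label{thm:xor}
Fix $k\ge2$ and $\delta>0$. There is a constant $C$ such that, for all $0<\eps<1/2$, semi-random $k$-XOR instances with $m\ge\eps^{-C}n^{k/2}$ constraints can be $(1/2+\eps)$-refuted
\begin{enumerate}
\item[(a)] with soundness error $\exp(-n^{\Omega(1)})$, in time $O(m)$ if $k\ne3$ and $O(mn^\delta)$ if $k=3$;
\item[(b)] with soundness error zero, in time $\eps^{-C}mn^{\delta}$ if $k$ is even and $\eps^{-C}mn^{1/2+\delta}$ if $k$ is odd.
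\end{enumerate}
\end{theorem}

The following table compares the bounds for odd $k$ and fixed $\eps$, omitting constant factors.

\begin{center}
\begin{tabular}{lllll}
\hline
 & model & constraints & time & soundness error\\
\hline
\cite{AGK21} & semi-random & $n^{k/2}\log^3n$ & at least $n^{k-1}$ & $0$\\
\cite{HKM23} & semi-random & $n^{k/2}\log n$ & at least $n^{k-1}$ & $0$\\
\cite{dOT23,SH26a} & random & $n^{k/2}$ & at least $n^{k-1}$ & $0$\\
Theorem~\ref{thm:xor}(b) & semi-random & $n^{k/2}$ & $n^{(k+1)/2+\delta}$ & $0$\\
Theorem~\ref{thm:xor}(a), $k\ge5$ & semi-random & $n^{k/2}$ & $n^{k/2}$ & $\exp(-n^{\Omega(1)})$\\
Theorem~\ref{thm:xor}(a), $k=3$ & semi-random & $n^{3/2}$ & $n^{3/2+\delta}$ & $\exp(-n^{\Omega(1)})$\\
\hline
\end{tabular}
\end{center}

For even $k$, known spectral certificates and the power method already give nearly linear time with small soundness error. There our contributions are exactly linear time and, in part (b), almost linear time with no error at all.

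The ideal statement would be a zero-error algorithm that runs in time $O(m)$ for every $k$ and needs $O(n^{k/2}/\eps^2)$ constraints. We fall short of it in three ways. First, part (b) loses a factor $n^\delta$, and a further $\sqrt n$ for odd $k$. Second, for $k=3$ we reach time $O(m)$ only when $m\ge n^{3/2}\eps^{-O(\sqrt{\log n})}$ (Remark~\ref{rem:three}). Third, our exponent $C$ is large, so the earlier algorithms need fewer constraints when $\eps$ is very small. For odd $k$, the first two losses involve the same obstacle: one step of our walk intersects two lists of length about $\sqrt n$.

\subsection{Related works}

Raghavendra, Rao and Schramm~\cite{RRS17} traded running time for constraints below $n^{k/2}$. Using the Kikuchi matrices of~\cite{WEM19}, Guruswami, Kothari and Manohar~\cite{GKM22} extended this trade-off to semi-random instances. Hsieh, Kothari and Mohanty~\cite{HKM23} reduced the loss to a single $\log n$. For fully random instances of odd arity, d'Orsi and Trevisan~\cite{dOT23} removed the logarithm in polynomial time, and Schmidhuber and Hastings~\cite{SH26a} removed it along the trade-off. The related hypergraph Moore bound was proved in~\cite{BKNPW26,SH26b}. We use none of these results, although our count of walks, like that of~\cite{SH26a}, exploits parity at the variables.

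Faster algorithms are known for \emph{planted} instances with random noise~\cite{FPV15,Ban26}. The closest to ours is that of Gupta, He, O'Donnell and Singer~\cite{GHOS25}, who use the birthday paradox in a Kikuchi graph to speed up detection. A detection algorithm need not be sound. It may, for example, rely on a small atypical set of constraints, on which a good assignment could behave arbitrarily.

Collisions between signed random walks go back to the bipartiteness tester of Goldreich and Ron~\cite{GR99}; see~\cite{PY23,Yos26,FR26} for tolerant and recent versions. Our collision experiment hides one walk among independent ones, as in multiple-try Metropolis sampling~\cite{LLW00}. That small connected pieces are the obstacle to expansion in a randomly signed graph is an idea of Bilu and Linial~\cite{BL06}. We simulate a greedy packing locally by the method of~\cite{NO08,YYI12}.

The bucketing in Section~\ref{sec:zero} is in the style of Blum, Kalai and Wasserman~\cite{BKW03}. Kothari, Lin and Manohar~\cite{KLM26} turned such bucketing into a refutation of dense linear systems by applying Cauchy--Schwarz inside small sub-buckets, and our soundness step is of that kind. Trimming a matrix through a Grothendieck-type factorization follows~\cite{LLV17}.

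\section{Overview of our approach}

\subsection{A smaller Kikuchi graph}
Let $k=2h+1$. Write each constraint as $(a,b,u)$, where $a$ and $u$ are $h$-tuples and $b$ is a single variable. The Cauchy--Schwarz trick multiplies constraints $(a,b,u)$ and $(a',b',u)$ that share $u$. We read the product as an edge between the \emph{states} $(a,b')$ and $(a',b)$. So a state consists of two tokens, and an edge slides each token along one constraint.

There are $N\approx n^{h+1}$ states. With $m=wn^{k/2}$ constraints the average degree is about $w^2$, and the neighbours of a state can be found in time about $\sqrt n$. Constraints that share too many variables are diverted to a $2$-XOR instance, as in~\cite{AGK21}. An algorithm that inspects only $N^{1/2+\delta}$ states then takes time about $n^{(k+3)/4}$, which is less than $m$ when $k>3$.

\subsection{Refuting by collisions}
Let $A$ be the signed transition matrix of this graph. A good assignment gives a Boolean vector $z$ with $\ip{z,Az}\ge\eta$, and hence $\ip{z,A^{2t}z}\ge\eta^{2t}$. For $t\approx\log N/\log w$ and a large constant $w$, this is at least $N^{-\delta}$.

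To detect it, we take a walk of length $2t$ and hide each half among $N^{1/2+\delta}$ independent walks from the same endpoint. We then average the signs of all pairs of walks that meet. The hidden pair is uniformly distributed among these, so the test is sound on every input. A likelihood ratio shows that there are usually many such pairs. Neither argument needs the graph to expand.

\subsection{Removing the logarithm}
For random signs the average should cancel. This requires different walks to have different \emph{labels}, where the label of a walk is the set of constraints that it uses an odd number of times. Labels are not spread out in a small dense piece of the graph, and when $w$ is constant the whole graph may consist of such pieces.

We therefore remove small dense sets of edges, called clumps, and refute them by trying all assignments to their variables. Afterwards, a walk is very unlikely to visit few variables. A walk that visits many variables is largely determined by its label, because parity dictates the last exit from each variable.

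\subsection{Removing the error}
For part (b) we build the whole graph and list all walks of a length that gives degree $N^\delta$. We then repeatedly restrict to a block of columns and square. After constantly many rounds the matrix is diagonal and its value can be read off. Randomness is used only to keep the lists short, and its effect on soundness is checked exactly.

\section{Preliminaries}

We work on a word RAM with $\Theta(\log m)$-bit words. Running times are expectations over the algorithm's coins and hold for every input. Uniform and Poisson variables are sampled exactly from random bits, and random reals are revealed bit by bit as comparisons demand. Throughout, $n$ is large and $\eps$ may depend on $n$. ``With high probability'' means with probability $1-n^{-\Omega(1)}$.

A \emph{$k$-XOR instance} is a list of $m$ constraints $e$, each with a tuple in $[n]^k$ and a sign $r_e\in\on$. Repeated tuples and repeated variables are allowed. Its \emph{bias} is $\max_x\frac1m\sum_er_ex^e$, where $x^e$ is the product of the variables in the tuple. Its value is $(1+\bias)/2$. It is \emph{semi-random} if the signs are independent and uniform.

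\begin{definition}[Token graph]\label{def:token}
An \emph{$(N,w)$-token graph} consists of the following.
\begin{enumerate}
\item Sets $V$ of variables and $E$ of constraints. Each constraint $e$ has a sign $r_e$ and two distinct \emph{ends} in $V$.
\item A set $\Omega$ of \emph{states} with $N/5\le|\Omega|\le N$. Each state carries one variable or two distinct variables, and has $d$ \emph{ports}, where $d\le2w^2$. Some ports are matched in pairs, called \emph{moves}. The other ports are \emph{dead}.
\item For each move $\mu$ between states $v$ and $v'$ (possibly $v=v'$), a \emph{label} $\lambda(\mu)=\{e_1,\dots,e_\tau\}\subseteq E$ of size $\tau\in\{1,2\}$. The variables on $v$ and $v'$ can be listed as $x_1,\dots,x_\tau$ and $x'_1,\dots,x'_\tau$ so that $e_i$ has ends $x_i,x'_i$. These are the \emph{variables of $\mu$}. The move and its two ports \emph{use} the constraints in $\lambda(\mu)$.
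\end{enumerate}
We require that each constraint is used by at most $d/w$ ports of any one state, and by at most $d\sqrt N$ ports altogether.
\end{definition}

The sign of a move is $r_\mu=\prod_{e\in\lambda(\mu)}r_e$. For $y\in\on^V$, let $z_y(v)$ be the product of $y_x$ over the variables $x$ on $v$, and put $\mu(y)=r_\mu z_y(v)z_y(v')$. The \emph{bias} of the token graph is
\[
\max_{y\in\on^V}\ \frac{2}{d|\Omega|}\sum_\mu\mu(y).
\]
The graph is \emph{semi-random} if the signs $r_e$ are independent and uniform. A \emph{query} either draws a uniformly random state, or returns the partner of a given port, together with the variables, label and sign involved.

Besides the inequalities of Chernoff, Hoeffding and McDiarmid, we use three known results.

\begin{fact}[{\cite{YYI12}}; see also~\cite{DMM26}]\label{fact:yyi}
Order the vertices of a graph $\Gamma$ uniformly at random. To decide whether a vertex is in the greedy maximal independent set, recursively examine its earlier neighbours in increasing order, stopping at the first one that is in the set. The expected number of calls, summed over all starting vertices, is $O(|V(\Gamma)|+|E(\Gamma)|)$.
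\end{fact}

\begin{fact}[Matrix Bernstein~\cite{Tro12}]\label{fact:bernstein}
Let $Z_i$ be independent symmetric $p\times p$ matrices with $\E Z_i=0$, $\|Z_i\|\le R$ and $\|\sum_i\E Z_i^2\|\le\sigma^2$. Then $\Pr[\|\sum_iZ_i\|\ge a]\le2p\exp\bigl(-\frac{a^2/2}{\sigma^2+Ra/3}\bigr)$ for all $a\ge0$.
\end{fact}

\begin{fact}[Grothendieck factorization; see~\cite{Pis12}]\label{fact:groth}
For a real matrix $B$, let $\|B\|_{\infty\to1}$ be the maximum of $y^\top Bz$ over Boolean $y,z$. There are probability vectors $p,p'$ such that, for all real $y,z$,
\[
|y^\top Bz|\le2\|B\|_{\infty\to1}\Bigl(\sum_ip_iy_i^2\Bigr)^{1/2}\Bigl(\sum_jp'_jz_j^2\Bigr)^{1/2}.
\]
\end{fact}

\section{Reduction to Token Graphs}

The technical core of the paper is the next theorem, proved in Sections~\ref{sec:mc} and~\ref{sec:zero}.

\begin{theorem}[Refuting token graphs]\label{thm:token}
Let $K\ge100$ be an integer, let $0<\eta\le1/2$, and let $N$ be large. Unsubscripted implied constants below are absolute.
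\begin{enumerate}
\item[(a)] Let $w\ge(2/\eta)^{8K}$. There is an algorithm that, given query access to an $(N,w)$-token graph, uses $N^{1/2+O(1/K)}w^{O(1)}$ time and queries. It refutes a graph of bias at least $\eta$ with probability at most $\exp(-N^{\Omega(1/K)})$. It refutes a semi-random graph with probability $1-N^{-\Omega(1/K)}$.
\item[(b)] Let $w\ge(2/\eta)^{C_K}$, where $C_K$ is large in terms of $K$. There is an algorithm that, given an explicit $(N,w)$-token graph, uses $N^{1+O(1/K)}w^{O(1)}$ time. It never refutes a graph of bias at least $\eta$. It refutes a semi-random graph with probability $1-\eta N^{-\Omega_K(1)}$.
\end{enumerate}
\end{theorem}

To apply it, let $h=\lfloor k/2\rfloor$ and let $w\ge16/\eps^2$ be an integer. Put $\Delta=w$ for even $k$ and $\Delta=w\lceil\sqrt n\rceil$ for odd $k$. Put $m_0=\Delta n^h$, which is $\Theta(wn^{k/2})$.

\begin{lemma}\label{lem:reduction}
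A $k$-XOR instance with $m_0$ constraints determines one or two $(N,w)$-token graphs, each with $n\le N=O(n^{\lceil k/2\rceil})$. Their constraints are constraints of the instance, with the same signs, and the rest of their structure depends only on the tuples. If the instance has bias at least $\eps$, one of the graphs has bias at least $\eps^2/128$.

After $O(m_0)$ preprocessing, a query takes time $O(1)$ for even $k$ and $O(w^2\sqrt n\log m_0)$ for odd $k$. The graphs can be written down in time $O(w^2n^{\lceil k/2\rceil})$.
\end{lemma}

\begin{proof}
\emph{One token.} Suppose we have at most $m_0$ equations $y_xy_{x'}=r_e$, with $x\ne x'$, on $3m_0/w$ variables, some of which may be unused. Put $d=w$. A variable with $g$ occurrences gets $\lfloor g/d\rfloor+1$ states that carry it, and each occurrence gets its own port among them. Equation $e$ becomes a move with label $\{e\}$. This is an $(N,w)$-token graph with $N=5m_0/w$, and we store it explicitly. If $\sum_er_ey_xy_{x'}\ge\eps m_0/2$ for some $y$, its bias is at least $\eps/5$.

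For even $k$, cut every tuple in half. Use one variable for each possible first half and one for each possible second half. This finishes the even case.

\smallskip
\emph{Peeling.} For odd $k$, write each tuple as $(a,b,u)\in[n]^h\times[n]\times[n]^h$. While $w$ remaining constraints have the same $(a,u)$, remove them, and introduce a variable standing for $x^ax^u$. The removed constraints become equations between this variable and $b$. Do the same for $(b,u)$, obtaining equations between a new variable and $a$. There are at most $m_0/w+n^h+n\le3m_0/w$ variables in all, so these equations give a one-token graph.

Let $E$ be the set of remaining constraints. We may now assume that $\sum_{e\in E}r_ex^e\ge\eps m_0/2$ for some $x$, since otherwise the one-token graph has bias at least $\eps/5$ whenever the instance has bias at least $\eps$.

\smallskip
\emph{Two tokens.} Replace each $a$ that occurs $g$ times in $E$ by $\lfloor g/\Delta\rfloor+1$ copies, each with at most $\Delta$ occurrences. Do the same for each $u$. From now on $a$ and $u$ denote copies. There are between $n^h$ and $2n^h$ of each kind. The variables of the graph are the $a$'s and the $b$'s, and the constraint $(a,b,u)$ has ends $a$ and $b$.

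A \emph{dart} is an ordered pair of distinct constraints $e=(a,b,u)$ and $e'=(a',b',u)$. It \emph{sits at} $(a,b')$. It is matched with the dart $(e',e)$, which sits at $(a',b)$, and the two form a move with label $\{e,e'\}$. Put $d=2w^2$. A pair $(a,b')$ at which $g$ darts sit gets $\lfloor g/d\rfloor$ \emph{full} states and one \emph{last} state, all carrying $a$ and $b'$. The darts fill their ports in lexicographic order.

There are at most $m_0\Delta\le4w^2n^{h+1}$ darts, so $n^{h+1}\le|\Omega|\le4n^{h+1}=:N$. After peeling, a constraint is the first member of fewer than $w$ darts at any one pair, and the second member of fewer than $w$. It lies in at most $2\Delta\le d\sqrt N$ darts altogether. So we have an $(N,w)$-token graph.

Put $y_a=x^a$ and $y_b=x_b$. Cauchy--Schwarz over $u$ gives
\[
\frac{\eps^2m_0^2}{4}\le2n^h\sum_u\Bigl(\sum_{e=(a,b,u)}r_ey_ay_b\Bigr)^2\le2n^h\Bigl(m_0+2\sum_\mu\mu(y)\Bigr).
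\]
Since $\Delta\ge16/\eps^2$, we get $2\sum_\mu\mu(y)\ge\eps^2m_0\Delta/16$. Also $d|\Omega|\le8m_0\Delta$, so the bias is at least $\eps^2/128$.

\smallskip
\emph{Running time.} Peeling and splitting take time $O(m_0)$ by radix sort. To list the darts at $(a,b')$, scan the at most $\Delta$ constraints containing $a$. For each, find by binary search the fewer than $w$ constraints that contain its $u$ and $b'$. This takes time $O(\Delta(w+\log m_0))$, and two such listings answer a port query.

To draw a state, pick a uniform element of $(\{\text{pairs }(a,b)\}\times[d])\sqcup(E\times[\Delta])$. In the first case return the last state of the pair. In the second case, $(e,i)$ names the dart formed by $e$ and the $i$-th constraint with the same $u$. Return the state holding this dart if the dart exists and the state is full, and otherwise try again. Every state arises from exactly $d$ outcomes, and a trial succeeds with probability at least $1/4$.

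Finally, listing and sorting all darts writes down the whole graph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:xor}]
We may assume $\delta\le1/4$. Let $\eta=\eps^2/128$, let $K$ be large in terms of $k/\delta$, and let $w$ be the least integer allowed by the relevant part of Theorem~\ref{thm:token}. Then $w=\eps^{-O_K(1)}$. An instance of value above $1/2+\eps$ has bias above $2\eps$.

(a) Draw $m_0$ constraints without replacement. If the instance has bias above $2\eps$, then by Hoeffding's inequality the sample has bias at least $\eps$, except with probability $\exp(-\eps^2m_0/2)$. Run Theorem~\ref{thm:token}(a) on the graphs of Lemma~\ref{lem:reduction}, and answer ``refuted'' if each is refuted. The time is
\begin{equation}\label{eq:time}
O(m)+w^{O(1)}n^{k/4+\delta}\quad(k\text{ even}),\qquad O(m)+w^{O(1)}n^{(k+3)/4+\delta}\quad(k\text{ odd}).
\end{equation}
For large $C$ this is $O(m)$ if $k\ne3$, and $O(mn^\delta)$ if $k=3$.

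(b) Split the constraints into groups of size $m_0$. For large $C$, at most $\eps m/2$ are left over. Run Theorem~\ref{thm:token}(b) on the graphs of each group. Answer ``refuted'' if all but an $\eps/2$ fraction of the groups have all their graphs refuted. In that case the bias is at most $\eps+\eps/2+\eps/2$. On a semi-random instance this happens with high probability, by Markov's inequality. The time is $(m/m_0)\,w^{O(1)}n^{\lceil k/2\rceil+\delta}$.
\end{proof}

\begin{remark}\label{rem:three}
The constants in Theorem~\ref{thm:token}(a) are absolute, so we may take $K=\lceil\sqrt{\log n}\rceil$. For $k=3$, the second term in \eqref{eq:time} then becomes $n^{3/2}\eps^{-O(\sqrt{\log n})}$. With that many constraints the time is $O(m)$, and both error probabilities are $o(1)$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:csp}]
By linear programming duality there is a multilinear polynomial $Q\ge P$ of degree at most $\ell$ with constant term $\opt_\ell(P)$. For each nonempty $S$ with $\widehat Q(S)\ne0$, form an $\ell$-XOR instance $\phi_S$ as follows. Restrict every constraint to the positions in $S$, and pad it with copies of one new variable. Its sign is the sign of $\widehat Q(S)$ times the product of the negation signs in $S$. Each $\phi_S$ is semi-random if the input is. The value of the input is at most $\opt_\ell(P)+\sum_S|\widehat Q(S)|\bias(\phi_S)$. Apply Theorem~\ref{thm:xor} to each $\phi_S$, with $\eps$ divided by a constant depending on $P$.
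\end{proof}

\section{Refuting Semi-random Token Graphs}\label{sec:mc}

This section proves Theorem~\ref{thm:token}(a). Let $s$ be the least positive even integer with $w^{Ks}\ge N^{100}$, and put
\[
t=Ks,\qquad W=w^s,\qquad D=\lceil256/\eta^2\rceil,\qquad M=\lceil\sqrt{NW}\,\rceil.
\]
The assumption $w\ge(2/\eta)^{8K}$ gives $w\ge4^{800}$ and
\begin{equation}\label{eq:params}
\max(w^2,N^{100/K})\le W\le w^2N^{100/K},\qquad(2/\eta)^{8t}\le W,\qquad88K^3D^4\le\sqrt w.
\end{equation}
In particular $2^t$, $d/2$ and $\log_2N$ are at most $W$, and $w^{t/10}\ge N^5W^5$. We can afford any overhead of the form $W^{O(1)}$.

A \emph{walk} is a start state and a sequence of ports, each belonging to the current state. We cross the move at that port, or stay put if the port is dead. Walks have length $t$ unless we say otherwise. There are $|\Omega|d^t$ of them, and reversal permutes them. Each state and each port of a uniformly random walk is uniformly distributed. The \emph{label} $\lambda(\gamma)$ of a walk is the symmetric difference of the labels of its moves. A walk \emph{visits} the variables carried by its states.

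\subsection{Decomposing the moves}

\begin{definition}[Clump]
A \emph{clump} is a nonempty set $Q$ of at most $s$ moves that have at most $|Q|/D$ variables in total, and whose labels are linearly independent in $\mathbb F_2^E$. Its bias is $\max_y\frac1{|Q|}\bigl|\sum_{\mu\in Q}\mu(y)\bigr|$.
\end{definition}

The bias of a clump can be computed by trying at most $2^{s/D}\le W$ assignments.

We choose a family of disjoint clumps at random. A \emph{candidate} is a walk $\gamma$, with states $v_0,\dots,v_t$, together with a set $F\subseteq\{0,\dots,t\}\times[d]$ of size at most $s$. The pair $(i,p)\in F$ names port $p$ of $v_i$. The candidate is \emph{valid} if the named ports all belong to moves and these moves form a clump. The number of sets $F$ is at most
\[
(ed(t+1)/s)^s\le(12Kw^2)^s\le W^3.
\]
Let each candidate arrive according to an independent Poisson process of rate $dW/d^t$ during the time interval $[0,1]$. When a valid candidate arrives, \emph{accept} its clump if it shares no move with a clump accepted earlier. The accepted clumps form the \emph{packing}, which does not depend on the signs.

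A move in no accepted clump is \emph{residual}. A walk is \emph{intact} if each of its steps is a residual move. It is \emph{clean} if no clump consists entirely of residual moves incident with its states. The sign $r(\gamma)$ of a walk is $\prod_{e\in\lambda(\gamma)}r_e$ if it is intact, and $0$ otherwise.

Let $A(v,v')$ be $1/d$ times the sum of $r_\mu$ over the ports of $v$ whose move $\mu$ is residual and leads to $v'$. This matrix is symmetric. Write $\ip{f,g}=\E_{v\in\Omega}f(v)g(v)$, and put
\[
\beta=\frac2{d|\Omega|}\sum_{Q\text{ accepted}}|Q|\bias(Q).
\]
Every move is residual or lies in exactly one accepted clump, so the bias of the graph is at most
\begin{equation}\label{eq:split}
\beta+\max_{z\in\on^\Omega}\ip{z,Az}.
\end{equation}

\begin{lemma}\label{lem:packing}
\begin{enumerate}
\item[(i)] The expected fraction of walks that are not clean is at most $1/W$.
\item[(ii)] The packing can be generated on demand, so as to report which accepted clump, if any, contains the move at a given port. There is an event $\mathcal G$ of probability at least $1-1/W$ with the following property. Given $\mathcal G$, a request costs $W^{O(1)}$ time and queries in expectation, provided that its port is uniformly distributed and independent of the arrivals.
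\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:beta}
If $s<D$, then $\beta=0$. Otherwise $\eta^{-2}=O(\log N)$, and for every packing and random signs, $\Pr[\beta\ge\eta/4]\le\exp(-\Omega(\sqrt N/\log N))$.
\end{lemma}

For the second term of \eqref{eq:split} we use the following \emph{collision experiment}. Draw a uniform state and two independent walks from it, ending at $v$ and $v'$. Reverse both. Draw a uniform pair $(I,I')\in[M]^2$, and call the reversed walks $\gamma_I$ and $\gamma'_{I'}$. Complete them to lists $\gamma_1,\dots,\gamma_M$ and $\gamma'_1,\dots,\gamma'_M$ by drawing independent walks from $v$ and from $v'$, respectively. Let $\cP$ be the set of pairs $(i,i')$ such that $\gamma_i$ and $\gamma'_{i'}$ end at the same state. Put
\[
Y=\frac1{|\cP|}\sum_{(i,i')\in\cP}r(\gamma_i)r(\gamma'_{i'}),\qquad\Psi=\E Y^2,
\]
where the expectation is over the experiment only.

\begin{lemma}\label{lem:collision}
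For all signs, all packings and all $z\in\on^\Omega$, we have $\ip{z,A^{2t}z}\le\sqrt\Psi$. The expectation of $\Psi$ over random signs and the packing is at most $12/W$.
\end{lemma}

We prove the three lemmas after showing how they give the theorem.

\subsection{Combining the two tests}

\begin{mdframed}
\begin{algorithm}[Refuting a token graph]\label{alg:main}\mbox{}
\begin{description}
\item[Given:] Query access to an $(N,w)$-token graph.
\item[Output:] ``Refuted'' or ``unknown''.
\item[Operation:] Generate one packing on demand. Answer ``unknown'' if the work ever exceeds $\sqrt NW^c$, where $c$ is a large absolute constant.
\begin{enumerate}
\item Draw $W$ uniform ports. For each, record the bias of the accepted clump containing its move, or $0$ if there is none. If the average is at least $3\eta/8$, answer ``unknown''.
\item Run the collision experiment $W$ times. If the average of $Y^2$ is at least $\frac12W^{-1/2}$, answer ``unknown''.
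\item Answer ``refuted''.
\end{enumerate}
\end{description}
\end{algorithm}
\end{mdframed}

\begin{proof}[Proof of Theorem~\ref{thm:token}(a)]
The bound on time and queries follows from the cap and \eqref{eq:params}.

Suppose the bias is at least $\eta$, and fix any packing. The cap can only lower the probability of ``refuted'', so we ignore it. The average in Step 1 has mean $\beta$. If $\beta\ge\eta/2$, Step 1 is passed with probability at most $\exp(-W\eta^2/32)\le\exp(-\sqrt W)$. Otherwise \eqref{eq:split} gives a Boolean $z$ with $\ip{z,Az}\ge\eta/2$. By Jensen's inequality in an eigenbasis of $A$, and by Lemma~\ref{lem:collision},
\[
\Psi\ge\ip{z,A^{2t}z}^2\ge(\eta/2)^{4t}\ge W^{-1/2}.
\]
By the Chernoff bound, Step 2 is then passed with probability at most $\exp(-\sqrt W/8)$.

Now let the signs be random. By Lemma~\ref{lem:beta} and Hoeffding's inequality, Step 1 is passed with probability $1-N^{-\Omega(1/K)}$. By Lemma~\ref{lem:collision} and Markov's inequality, Step 2 fails with probability at most $24W^{-1/2}$.

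It remains to check that the cap is rarely reached. The algorithm makes at most $W+2MtW$ requests to the packing. Walks are drawn without regard to the packing, so each request is at a uniformly distributed port independent of the arrivals. Each $Y$ is computed by sorting the endpoints. By Lemma~\ref{lem:packing}(ii), the expected work given $\mathcal G$ is $\sqrt NW^{O(1)}$. So the cap is reached with probability $O(1/W)$.
\end{proof}

\subsection{The clumps: proofs of Lemmas~\ref{lem:packing} and~\ref{lem:beta}}

\begin{proof}[Proof of Lemma~\ref{lem:packing}]
(i) Let $f(\theta)$ be the fraction of walks having a valid candidate whose clump is disjoint from all clumps accepted by time $\theta$. Then $f$ is nonincreasing, and $f(1)$ is the fraction of walks that are not clean. At time $\theta$, clumps are accepted at rate at least $f(\theta)|\Omega|d^t\cdot dW/d^t$. There are at most $d|\Omega|/2$ acceptances in all, since each consumes a move. Hence $\E f(1)\le1/(2W)$.

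(ii) Fix a state $v$ and a position $i$. The number of arrivals with $v_i=v$, valid or not, is Poisson with mean at most $dW^4$. Each has a uniform time, a uniform set $F$, and a uniform walk subject to $v_i=v$. Such a walk is drawn by running backwards and forwards from $v$.

The first time we need the arrivals for $(v,i)$, we draw them in this way. We discard those whose walk passes through a pair $(v',i')$ that was treated before, and we add the stored arrivals that have $v_i=v$. A Poisson process is independent on disjoint sets, so this simulation is exact.

The expected number of arrivals whose walk meets a given state is at most $(t+1)dW^4\le W^6$. Let $\mathcal G$ be the event that this number is at most $2W^6$ for every state. It fails with probability at most $Ne^{-W^6/3}\le1/W$, and it does not depend on the arrival times.

Let $\Gamma$ be the graph on the valid arrivals in which two are adjacent if their clumps share a move. The packing is the greedy maximal independent set of $\Gamma$ in order of arrival. Given the arrivals without their times, this order is uniform. An arrival whose clump contains a move $\mu$ meets one of the two states of $\mu$. So under $\mathcal G$ the graph $\Gamma$ has at most $2W^6|\Omega|$ vertices and maximum degree at most $4sW^6$, and a neighbourhood can be listed at expected cost $W^{O(1)}$.

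To answer a request, run the procedure of Fact~\ref{fact:yyi} on every valid arrival whose clump contains the move. Each arrival is relevant to at most $2s$ of the $d|\Omega|$ ports. For a uniform port, the expected number of calls is therefore
\[
\frac{2s}{d|\Omega|}\cdot O\bigl(|V(\Gamma)|+|E(\Gamma)|\bigr)=W^{O(1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:beta}]
A clump has between $D$ and $s$ moves, so there is none if $s<D$. Otherwise $\eta^{-2}\le s=O(\log N)$.

The moves of a clump $Q$ have linearly independent labels, so their signs are independent and uniform. Its bias is thus a maximum of at most $2^{|Q|/D+1}$ averages of $|Q|$ independent signs. Hence
\[
\E\bias(Q)\le\sqrt{\frac{2\ln2^{|Q|/D+1}}{|Q|}}\le\frac2{\sqrt D}\le\frac\eta8,
\]
and so $\E\beta\le\eta/8$.

Let $\varphi_e$ be the fraction of ports that use $e$. Then $\varphi_e\le5/\sqrt N$ and $\sum_e\varphi_e\le2$. Flipping $r_e$ changes $\beta$ by at most $2\varphi_e$. McDiarmid's inequality gives $\Pr[\beta\ge\eta/4]\le\exp(-\eta^2\sqrt N/1280)$.
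\end{proof}

\subsection{The labels of residual walks}

Call an intact walk \emph{bad} if $s\ge4D$ and it visits at most $t/4$ variables. Call every other intact walk \emph{good}. We show that the labels of good walks are spread out, and that bad walks are rare.

\begin{lemma}\label{lem:good}
Fix a packing, a start state and a set $U\subseteq E$. A random walk from this state is good and has label $U$ with probability at most $w^{-t/10}$.
\end{lemma}

\begin{proof}
Suppose first that $s\ge4D$, so that a good walk visits more than $t/4$ variables. Call step $i$ a \emph{last exit from $x$} if $v_{i-1}$ is the last state of the walk that carries $x$. Every visited variable that is not on $v_t$ has a last exit, and a step is a last exit from at most two variables. So at least $t/8-1$ steps are last exits. Specify these steps, and for each of them the token concerned. This can be done in at most $3^t$ ways.

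Let step $i$ be a last exit from $x$. It uses exactly one constraint with end $x$, and later steps use none. So this constraint is the only one with end $x$ in the symmetric difference of $U$ and the label of the first $i-1$ steps. It is therefore determined by the specification, by $U$ and by the past. The probability that step $i$ uses it is at most $1/w$. The total probability is at most $3^tw^{1-t/8}\le w^{-t/10}$.

Suppose now that $s<4D$. Then $4t\le16KD\le\sqrt w$. We may assume $|U|\le2t$. Call a step \emph{predicted} if it uses a constraint that is in $U$ or was used earlier. There are at most $4t$ such constraints, so a step is predicted with conditional probability at most $4t/w\le w^{-1/2}$.

In an intact walk with label $U$, an unpredicted step introduces a new constraint outside $U$. That constraint must be used again, by a predicted step. A step uses at most two constraints, so at least $t/3$ steps are predicted. The total probability is at most $2^tw^{-t/6}\le w^{-t/10}$.
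\end{proof}

Clumps have at most $s=t/K$ moves. The next lemma shows that excluding them already forces sparsity at the scale of a whole walk. A move lies \emph{inside} a set $X$ if all its variables are in $X$.

\begin{lemma}\label{lem:sparse}
Let $s\ge4D$. Let $\cM$ be a set of moves that contains no clump, and let $X$ be a nonempty set of at most $t/4$ variables. The moves of $\cM$ inside $X$ use at most $\sqrt w\,|X|/4$ constraints.
\end{lemma}

\begin{proof}
Among the moves of $\cM$ inside $X$, let $\mathcal B$ be a maximal family with linearly independent labels. Every constraint in question is used by a move of $\mathcal B$, so there are at most $2|\mathcal B|$ of them. By \eqref{eq:params}, it suffices to show that $|\mathcal B|\le11K^3D^4|X|$.

Let $\nu=\min(|X|,\lfloor s/D\rfloor)$. Fewer than $D\nu$ moves of $\mathcal B$ lie inside any set of $\nu$ variables, because $D\nu$ of them would form a clump. If $\nu=|X|$, we are done. Otherwise $\nu\ge4$ and $|X|/\nu\le KD$. A move has at most four variables, so it lies inside a random $\nu$-subset of $X$ with probability at least $\frac3{32}(\nu/|X|)^4$. Therefore
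\[
|\mathcal B|\le\tfrac{32}3D\nu\,(|X|/\nu)^4\le11K^3D^4|X|.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:bad}
The expected fraction of walks that are bad is at most $2/W$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:packing}(i), it suffices to fix the packing and show that at most a $1/W$ fraction of the walks are both bad and clean. Let $\gamma$ be such a walk. Let $X_1$ be the set of variables it visits, so $|X_1|\le t/4$. Let $\cM$ be the set of residual moves incident with its states. Since $\gamma$ is clean, $\cM$ contains no clump.

\smallskip
\emph{Ranks.} Given $X_j$, define the degree of $x\in X_j$ as the number of constraints with end $x$ that are used by moves of $\cM$ inside $X_j$. Let $X_{j+1}$ consist of the variables of degree above $\sqrt w$. By Lemma~\ref{lem:sparse}, $|X_{j+1}|\le|X_j|/2$. The \emph{rank} of $x$ is the largest $j$ with $x\in X_j$. The ranks sum to $\sum_j|X_j|\le t/2$. The rank of a state whose variables lie in $X_1$ is the least rank of a variable on it.

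Let $v$ be a state of $\gamma$ of rank $j$, and let $x$ be a variable of rank $j$ on it. Consider a residual move from $v$ to a state of rank at least $j$. It lies in $\cM$, it lies inside $X_j$, and it uses a constraint with end $x$. There are at most $\sqrt w$ such constraints, and each is used by at most $d/w$ ports of $v$. So
\begin{equation}\label{eq:few}
\text{at most $d/\sqrt w$ ports of $v$ have a residual move to a state of rank at least $j$.}
\end{equation}

Call a step \emph{cheap} if it does not lower the rank and visits no new variable. The reverse of $\gamma$ is also bad and clean, with the same ranks. In one of the two directions, at least $t/2$ steps do not lower the rank. In either direction, at most $t/4$ steps visit a new variable. So $\gamma$ or its reverse has at least $t/4$ cheap steps. At the cost of a factor $2$, we count only the walks that have at least $t/4$ cheap steps themselves.

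\smallskip
\emph{Counting.} Specify the set of cheap steps, in at most $2^t$ ways. Specify also the ranks of the variables in order of first appearance, with ties broken in a fixed way. This is a sequence of positive integers with sum at most $t/2$, so there are at most $2^{t/2}$ choices.

Fix the specification and reveal a random walk step by step. Before step $i$, we know the specified ranks of all variables visited so far. So we know the set $S_i$ of ports through which step $i$ would be a residual move and cheap with respect to these ranks. If the walk is one that we are counting and matches the specification, then at every specified step it picks a port of $S_i$, and $|S_i|\le d/\sqrt w$ by \eqref{eq:few}. Given the past, these two things hold together with probability at most $w^{-1/2}$.

The fraction of bad clean walks is therefore at most $2\cdot2^{3t/2}w^{-t/8}\le w^{-t/10}\le1/W$.
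\end{proof}

\subsection{The collision experiment: proof of Lemma~\ref{lem:collision}}

Call $v$, $v'$ and the two lists of walks the \emph{data}. A given outcome of the data and of $(I,I')$ has probability
\[
\frac1{M^2|\Omega|}\,d^{-2Mt}\cdot\mathbf1[(I,I')\in\cP].
\]
This has two consequences. First, given the data, $(I,I')$ is uniform on $\cP$. Second, let $\Pr_0$ be the law under which $v$ and $v'$ are independent and uniform, and all $2M$ walks from them are independent. Then the law of the data has density
\begin{equation}\label{eq:density}
\frac{|\Omega|\,|\cP|}{M^2}\le N
\end{equation}
with respect to $\Pr_0$.

The first consequence gives, for every Boolean $z$,
\[
\ip{z,A^{2t}z}=\ip{A^tz,A^tz}=\E\bigl[z(v)z(v')\,r(\gamma_I)r(\gamma'_{I'})\bigr]=\E\bigl[z(v)z(v')Y\bigr]\le\sqrt\Psi.
\]

Now let the signs and the packing be random. Write $Y=Y_1+Y_2$, where $Y_1$ collects the pairs in $\cP$ whose two walks are both good. Then $|Y_2|$ is at most the fraction of pairs in $\cP$ that contain a bad walk. The expectation of this fraction is the probability that $\gamma_I$ or $\gamma'_{I'}$ is bad. Each of these walks is uniform, so Lemma~\ref{lem:bad} gives $\E Y_2^2\le\E|Y_2|\le4/W$.

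Let $\mathcal E$ be the event that two distinct pairs $(i,i')$ and $(j,j')$ in $[M]^2$ consist of good walks and satisfy
\[
\lambda(\gamma_i)\,\triangle\,\lambda(\gamma'_{i'})=\lambda(\gamma_j)\,\triangle\,\lambda(\gamma'_{j'}).
\]
Outside $\mathcal E$, the terms of $Y_1$ are distinct monomials in the signs, and so they are orthogonal. Hence $\E Y_1^2\le\E[1/|\cP|]+\Pr[\mathcal E]$. By \eqref{eq:density}, $\E[1/|\cP|]\le N/M^2\le1/W$.

To bound $\Pr_0[\mathcal E]$, fix the two pairs and suppose that $i\ne j$. The case $i'\ne j'$ is symmetric. Given $v$, $v'$ and all the other walks, $\gamma_i$ must be good and have a prescribed label. By Lemma~\ref{lem:good} and \eqref{eq:density},
\[
\Pr[\mathcal E]\le NM^4w^{-t/10}\le16N^3W^2\cdot N^{-5}W^{-5}\le1/W.
\]
Altogether, $\E\Psi\le2\E Y_1^2+2\E Y_2^2\le12/W$. \qed

\section{Refuting Without Error}\label{sec:zero}

This section proves Theorem~\ref{thm:token}(b). The new ingredient is a worst-case algorithm that certifies a small $\infty\to1$ norm in almost linear time.

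A \emph{system of degree $\Delta$} on $\Omega$ is a list $\Phi$ of $\Delta|\Omega|$ \emph{entries} $(i,j,\sigma)\in\Omega\times\Omega\times\{0,\pm1\}$. We call $i$ the row and $j$ the column of the entry. The matrix of $\Phi$ is $B_\Phi=\sum\sigma\,\mathbf e_i\mathbf e_j^\top$, and $\bias(\Phi)=\|B_\Phi\|_{\infty\to1}/|\Phi|$.

\begin{lemma}\label{lem:certify}
Fix an integer $J\ge1$. Let $L$ be an integer that is large in terms of $J$, with $L^J\ge|\Omega|$. Put $\theta=32L^{-1/(J2^{J+2})}$. There is an algorithm that takes a system $\Phi$ of degree $\Delta$ with at most $\Delta$ nonzero entries in each row and each column, and runs in time $O_J(L^6|\Phi|)$. It never accepts if $\bias(\Phi)\ge\theta$. It accepts with probability $1-O_J(L^{-1/(4J)})$ if $\bias(\Phi)\le1/(2L^2)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:token}(b)]
Keep the notation of Section~\ref{sec:mc}, and put $J=K^2$ and $L=\lfloor W^{1/(17K)}\rfloor$. When $C_K$ is large, we have
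\[
L^J\ge N,\qquad W^{-1/(8K)}\le\frac1{2L^2},\qquad(\eta/2)^s\ge W^{-1/C_K}\ge\theta.
\]
Generate the whole packing and compute $\beta$ exactly. Let $\Phi$ have one entry (start, end, sign) for each walk of length $s$. It has degree $d^s\le W^3$, with exactly $d^s$ entries in each row and column. Its matrix is $d^sA^s$. Since $s$ is even, this matrix is positive semidefinite, so $\bias(\Phi)=\max_{z\in\on^\Omega}\ip{z,A^sz}$. Answer ``refuted'' if $\beta<\eta/2$ and the algorithm of Lemma~\ref{lem:certify} accepts $\Phi$. The time is $NW^{O(1)}$.

If the graph has bias at least $\eta$ and $\beta<\eta/2$, then \eqref{eq:split} and Jensen's inequality give $\bias(\Phi)\ge(\eta/2)^s\ge\theta$. So the algorithm never errs.

For random signs, Lemma~\ref{lem:collision} gives $\Psi\le W^{-1/2}$ with probability at least $1-12W^{-1/2}$. In that case $\ip{z,A^sz}^{2K}\le\ip{z,A^{2t}z}\le W^{-1/4}$ for every Boolean $z$, so $\bias(\Phi)\le1/(2L^2)$. The total failure probability is $W^{-\Omega_K(1)}$ plus the bound in Lemma~\ref{lem:beta}. For large $C_K$, this is at most $\eta N^{-\Omega_K(1)}$.
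\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:certify}]
Name the elements of $\Omega$ by distinct strings of $J$ digits in base $L$. Let $\Phi_0$ repeat each entry of $\Phi$ exactly $L^4$ times. Put $q=\lceil L^{1/J}\rceil$, $\theta_0=\theta$ and $\theta_{\ell+1}=\theta_\ell^2/32$. The $\theta_\ell$ decrease to $\theta_J=32L^{-1/(4J)}$, and $1/q\le\theta_J^2/32$.

\smallskip
\emph{The algorithm.} For $\ell=0,\dots,J-1$, let $\Delta$ now denote the degree of $\Phi_\ell$, and do the following.
\begin{enumerate}
\item Put each entry in a bucket according to its row and digit $\ell+1$ of its column. Add $\Delta/L$ dummy entries of sign $0$ to each of the $L|\Omega|$ buckets. This doubles the number of entries.
\item Draw $2|\Phi_\ell|$ independent $q$-tuples. For each tuple, pick a bucket with probability proportional to its size, and then $q$ independent uniform entries of that bucket.
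\item Let $n_f$ be the number of times the entry $f\in\Phi_\ell$ was drawn. Reject if $\sum_f|n_f-q|>q|\Phi_\ell|\theta_\ell/2$.
\item For each tuple $((i,j_a,\sigma_a))_{a\in[q]}$ and all $a,b\in[q]$, put the entry $(j_a,j_b,\sigma_a\sigma_b)$ in $\Phi_{\ell+1}$, with its sign replaced by $0$ if $a=b$.
\end{enumerate}
The new system has degree $\Delta'=2q^2\Delta$. By induction, the row and column of every nonzero entry of $\Phi_\ell$ agree in their first $\ell$ digits. So $B_{\Phi_J}$ is diagonal, and we can compute $\bias(\Phi_J)$ exactly. Accept if it is below $\theta_J$. The time is $O_J(L^4q^{2J}|\Phi|)=O_J(L^6|\Phi|)$.

\smallskip
\emph{Soundness.} Suppose that $y^\top B_{\Phi_\ell}z\ge\theta_\ell|\Phi_\ell|$ for Boolean $y,z$, and that Step 3 does not reject. Then the sum of $\sigma y_iz_j$ over all drawn entries is at least $q|\Phi_\ell|\theta_\ell/2$. The entries of a tuple share a row, so $|\frac1q\sum_a\sigma_az_{j_a}|$ has average at least $\theta_\ell/4$ over the tuples. Its square has average at least $\theta_\ell^2/16$. Removing the terms with $a=b$ costs at most $1/q$. Hence $\bias(\Phi_{\ell+1})\ge\theta_{\ell+1}$, and by induction the algorithm does not accept if $\bias(\Phi)\ge\theta$.

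\smallskip
\emph{Completeness.} Each position of a tuple holds a given entry with probability $1/(2|\Phi_\ell|)$, so $\E n_f=q$. Every bucket has size at least $\Delta/L\ge q$, so the second moment of the number of copies of $f$ in one tuple is at most $q/|\Phi_\ell|$. Thus $n_f$ has variance at most $2q$. By Markov's inequality, Step 3 rejects with probability at most $2\sqrt{2/q}/\theta_J=O(L^{-1/(4J)})$. We ignore this step from now on.

Assume $\bias(\Phi)\le1/(2L^2)$. For the analysis, we mark some entries as \emph{exceptional} and maintain two properties:
\begin{enumerate}
\item[(A)] each column has at most $\Delta$ nonzero entries;
\item[(B)] the matrix $B$ of the non-exceptional entries has $\|B\|\le\Delta/L$.
\end{enumerate}
Apply Fact~\ref{fact:groth} to $B_{\Phi_0}$. Mark the entries in rows with $p_i>L/|\Omega|$ and in columns with $p'_j>L/|\Omega|$. These form at most a $2/L$ fraction of $\Phi_0$, if we count only nonzero entries and leave the others unmarked. The remaining matrix has norm at most $2\cdot\frac{\Delta|\Omega|}{2L^2}\cdot\frac L{|\Omega|}=\Delta/L$. So (A) and (B) hold for $\Phi_0$.

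An entry of $\Phi_{\ell+1}$ is exceptional if either of the two entries that formed it is. Because of the dummies, the expected exceptional fraction does not increase. Suppose that (A) and (B) hold for $\Phi_\ell$.

For (A), a tuple contributes at most $q^2$ nonzero entries to a given column, and the expected total is at most $q^2\Delta=\Delta'/2$. By the Chernoff bound, (A) fails for $\Phi_{\ell+1}$ with probability at most $|\Omega|e^{-\Delta/3}$.

For (B), let $B'$ be the matrix of the non-exceptional entries of $\Phi_{\ell+1}$. Let $\Pi_g$ project onto the coordinates whose digit $\ell+1$ equals $g$. The non-exceptional entries of bucket $(i,g)$ sum to the vector $b_{i,g}=\Pi_gB^\top\mathbf e_i$. Therefore
\[
0\preceq\E B'=q(q-1)\sum_{i,g}\frac{b_{i,g}b_{i,g}^\top}{|\text{bucket }(i,g)|}\preceq\frac{q^2L}{\Delta}\sum_g\Pi_gB^\top B\,\Pi_g.
\]
The last sum is block diagonal, so $\|\E B'\|\le\frac{q^2L}\Delta\|B\|^2\le\Delta'/(2L)$.

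The matrix $B'$ is a sum of independent symmetric matrices $Z$, one for each tuple, with $\|Z\|\le q^2$. Also $Z^2$ is at most $q^4$ times the projection onto the columns of the nonzero entries in the tuple. By (A), $\|\sum\E Z^2\|\le q^5\Delta$. Apply Fact~\ref{fact:bernstein} to the matrices $Z-\E Z$, with $R=2q^2$ and $a=\Delta'/(2L)$. It shows that (B) fails for $\Phi_{\ell+1}$ with probability at most
\[
2|\Omega|\exp\Bigl(-\frac\Delta{4qL^2}\Bigr)\le2L^Je^{-L/4}.
\]

Finally, by Markov's inequality, the exceptional fraction of $\Phi_J$ is at most $L^{-1/2}$ with probability at least $1-2L^{-1/2}$. If this and (B) hold, then $\bias(\Phi_J)\le1/L+L^{-1/2}<\theta_J$, and the algorithm accepts.
\end{proof}

\end{document}
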